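\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Def}[Thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\hozo}{H^1_0(\Omega)}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\begin{center}
{\Large\bf Equidistributed multibump nodal solutions\\[1mm]
for an indefinite superlinear elliptic problem}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\bf Abstract}
\end{center}
\noindent We prove that, for a generic smooth weight, an indefinite superlinear
elliptic problem has high energy nodal solutions which share their energy among
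the positivity components of the weight in any prescribed proportions, and which
equidistribute inside each component according to an explicit law. The result
holds in every dimension and for every subcritical exponent, with no large
parameter and no symmetry of the domain. The proof rests on a Weyl law for the
minimax levels.

\section{Introduction}
Let $\Omega\subset\R^N$, $N\geq 1$, be a smooth bounded domain and let
$2<p<2^*$, where $2^*=2N/(N-2)$ if $N\geq3$ and $2^*=+\infty$ otherwise.
Fix any $\mu>0$. For $a\in C^\infty(\bar\Omega)$ we study the $\hozo$ solutions of
\begin{equation}\label{main}
-\Delta u=(a^+-\mu a^-)|u|^{p-2}u\quad\mbox{in}\ \Omega,
\end{equation}
where $a^\pm=\max\{\pm a,0\}$. Two exponents will appear throughout:
$$
\alpha=\frac{N(p-2)}{2p}\in(0,1),\qquad
\sigma=\frac{2N}{2N-(N-2)p}=\frac{N}{p(1-\alpha)}.
$$
We write $\|u\|^2=\int|\nabla u|^2$. To a function $u\not\equiv0$, and to a
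component $\omega_i$ of $\Omega^+=\{x\in\Omega:a(x)>0\}$, we attach the
probability measures
\begin{equation}\label{measures}
\lambda_u=\frac{|\nabla u|^2\,dx}{\|u\|^2},\qquad
\nu_i=\frac{(a^+)^\sigma\,{\bf 1}_{\omega_i}\,dx}{\int_{\omega_i}(a^+)^\sigma}.
\end{equation}
Convergence of measures is meant in duality with $C(\bar\Omega)$. We shall prove

\begin{Thm}\label{generic}
There is a residual subset $\mathcal R$ of $C^\infty(\bar\Omega)$ with the
following property. If $a\in\mathcal R$ and $a^+\not\equiv0$, then $\Omega^+$ has
finitely many components $\omega_1,\ldots,\omega_L$ and, for all
$t_1,\ldots,t_L\geq0$ with sum $1$, there are solutions $u_n$ of {\rm(\ref{main})}
such that $\|u_n\|\to+\infty$ and
\begin{equation}\label{limit}
\lambda_{u_n}\rightharpoonup\nu^t:=t_1\nu_1+\cdots+t_L\nu_L.
\end{equation}
Moreover, if $t_i>0$ and $B$ is any ball contained in $\omega_i$, then $u_n$
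changes sign in $B$ for all large $n$.
\end{Thm}

For large $\mu$, positive solutions of (\ref{main}) concentrated on any chosen
family of components were found in \cite{GHZ} for $N=1$ and in \cite{BGH} for all
$N$. Gir\~ao and Gomes \cite{GG} added the possibility of prescribing a change of
sign in some of the components. Their solutions have bounded energy, and the
components are decoupled by letting $\mu\to+\infty$. The one-dimensional results
of \cite{BBV} and \cite{FLS} on positive solutions also rely on a large parameter.

For $N=1$ it is known that fast oscillation can take the place of the parameter.
Terracini and Verzini \cite{TV} obtained solutions with any sufficiently large
number of zeros in each positivity interval; see also \cite{CDP}. These arguments
rest on counting zeros. Theorem~\ref{generic} is a counterpart in any dimension,
in which the energy of a bump replaces its number of zeros.

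The theorem also describes the solutions inside a component, and to our knowledge
this is new even when $a>0$ in $\bar\Omega$. Unbounded sequences of solutions have
been known since \cite{AR}, and since \cite{AT} for indefinite weights. For the
relations between their energies, Morse indices and nodal sets see \cite{EG}. We
know of no earlier result which identifies the limiting distribution of such a
sequence in a general domain with $N\geq2$, or which shows that its nodal sets
become dense.

Theorem~\ref{generic} is deduced from a statement about every weight. Here it is
enough that $\Omega$ be bounded and Lipschitz, and that $b\in C(\bar\Omega)$ satisfy
\begin{equation}\label{hyp}
\begin{array}{l}
\{x\in\bar\Omega:b(x)\geq0\}=F_1\cup\cdots\cup F_L,\quad F_i\ \mbox{compact and disjoint},\\[1mm]
\omega_i:=\{x\in\Omega\cap F_i:b(x)>0\}\neq\emptyset,\quad i=1,\ldots,L.
\end{array}
\end{equation}
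For $L=1$ this only says that $b^+\not\equiv0$. We put $\Omega^+=\cup_i\omega_i$
and define $\nu_i$ and $\nu^t$ as above, with $b$ in place of $a$.

\begin{Thm}\label{closing}
Assume {\rm(\ref{hyp})} and let $t_1,\ldots,t_L\geq0$ have sum $1$. For every large
$E$ there are $\phi_E\in C_c^\infty(\Omega^+)$, with $|\phi_E|\leq b^+/2$, and a
solution $u_E\in\hozo$ of $-\Delta u=(b+\phi_E)|u|^{p-2}u$ such that, as $E\to+\infty$,
$$
\phi_E\to0\ \mbox{in}\ C^\infty(\bar\Omega),\qquad
\Big(\frac12-\frac1p\Big)\frac{\|u_E\|^2}{E}\to1,\qquad
\lambda_{u_E}\rightharpoonup\nu^t.
$$
\end{Thm}

The exponent $\sigma$ comes from the asymptotics of the symmetric minimax levels
$c_k$, which we define with the cohomological index in Section~2. For constant
weights, Bahri and Lions \cite{BL} and Tanaka \cite{T} showed that levels of this
kind have order $k^{1/\alpha}$. We need the exact asymptotics:

\begin{Thm}\label{weyl}
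There is $\kappa=\kappa(N,p)\in(0,+\infty)$ such that, for every bounded Lipschitz
domain $\Omega$ and every $b\in C(\bar\Omega)$ with $b^+\not\equiv0$,
$$
\lim_{k\to\infty}\frac{k}{c_k^\alpha}=\kappa\Big(\int_\Omega(b^+)^\sigma\Big)^{1-\alpha}.
$$
\end{Thm}

For constant weights our proof follows Gromov's superadditivity scheme, as carried
out in \cite{LMN} for the volume spectrum and in \cite{M} for the $p$-Laplacian.
Variable weights call for another argument, because for $p>2$ Neumann bracketing
loses a factor that grows with the number of pieces. We cut a function into pieces
and dilate each one so as to absorb the weight.

The idea of combining a Weyl law with small perturbations and Baire's theorem is
due to Irie \cite{I}. It gave the generic density and equidistribution of minimal
hypersurfaces in \cite{IMN} and \cite{MNS}; see also \cite{GaGu} and \cite{DH}. In
\cite{MNS} one differentiates the minimax values, and it is an average of many
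critical points that equidistributes. In (\ref{limit}) there is no average. We
build an almost optimal minimax family whose highest points are all
equidistributed, and we deform it only where finitely many moments of $|u|^p$ are
close to the desired values. This is in the spirit of the location principles of
\cite{Gh}. What stops the deformation is an exact solution for a nearby weight.

To prescribe the numbers $t_i$ we change the sign of each bump separately. This is
not a symmetry of the problem, but an energy form of the Keller--Osserman estimate
\cite{K}, \cite{O} bounds the error by a constant. We restore the symmetry one
dimension at a time, as in the perturbation method of \cite{BB} and \cite{S}. At
energy $E$ the total cost is $O(E^\alpha)$, which is negligible exactly when $p<2^*$.

The set $\mathcal R$ depends on $\Omega$, $p$ and $\mu$, and we do not know if the
conclusion of Theorem~\ref{generic} holds for every weight satisfying (\ref{hyp}).
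When $t_i=0$ we only assert that the share of $\omega_i$ tends to zero.

Section~2 contains the Weyl law. In Section~3 we construct the minimax family, and
in Section~4 we deform it and obtain Theorem~\ref{closing}. Section~5 passes to
generic weights.

\section{Asymptotics of the minimax levels}
We use singular cohomology with coefficients in $\mathbb Z_2$. If $Y$ is a metric
space with a free involution, let $w\in H^1(Y/\pm)$ be the class of the double
cover. The index of \cite{FR} is
$$
\ind Y=\sup\{k\geq1:w^{k-1}\neq0\},\qquad\ind\emptyset=0.
$$
By a {\em $k$-complex} we mean a finite simplicial complex with a free simplicial
involution, of dimension $k-1$ and index $k$. All maps are continuous. We need
three facts.
\begin{enumerate}
\item[(i)] If there is an odd map $Y\to Y'$, then $\ind Y\leq\ind Y'$. A complex of
dimension less than $k$ has index at most $k$.
\item[(ii)] The join of a $k$-complex and a $k'$-complex is a $(k+k')$-complex.
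Indeed, $\ind(K*K')\geq\ind K+\ind K'$ by \cite[Section 4]{M}.
\item[(iii)] If $\ind Y\geq k\geq1$, there is an odd map from a $k$-complex to $Y$.
Indeed, a singular cycle on which $w^{k-1}$ does not vanish is carried by a map
from a finite complex of dimension $k-1$ to $Y/\pm$, and we pull back the double cover.
\end{enumerate}

Let $U\subset\R^N$ be open and bounded, and $b\in L^\infty(U)$. Functions of
$H^1_0(U)$ are extended by zero. We set
$$
I_b(v)=\frac12\|v\|^2-\frac1p\int b|v|^p,\qquad \cE_b(v)=\sup_{r>0}I_b(rv).
$$
For $v\neq0$ we have $\cE_b(v)=+\infty$ if $\int b|v|^p\leq0$, and otherwise
\begin{equation}\label{ray}
\cE_b(v)=\Big(\frac12-\frac1p\Big)\left(\frac{\|v\|^p}{\int b|v|^p}\right)^{\frac2{p-2}}.
\end{equation}
On the Nehari manifold, where $v\neq0$ and $\|v\|^2=\int b|v|^p$, the functionals
$\cE_b$ and $I_b$ coincide.

\begin{Def}
For $E>0$,
$$
S(U,b,E)=\{v\in H^1_0(U)\setminus\{0\}:\cE_b(v)<E\},\qquad k(U,b,E)=\ind S(U,b,E).
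$$
The minimax levels are $c_k=\inf\{E:k(\Omega,b,E)\geq k\}$.
\end{Def}

The set $S(U,b,E)$ is open, and it increases with $U$, $b$ and $E$. If $v_1$ and
$v_2$ live on disjoint open sets $U_1,U_2\subset U$, then
$\cE_b(\theta v_1+(1-\theta)v_2)\leq\cE_b(v_1)+\cE_b(v_2)$ for $0\leq\theta\leq1$.
So (i)--(iii) give
\begin{equation}\label{super}
k(U,b,E_1+E_2)\geq k(U_1,b,E_1)+k(U_2,b,E_2).
\end{equation}
The dilation $v_r(x)=r^{(2-N)/2}v(x/r)$ satisfies
\begin{equation}\label{dilation}
\|v_r\|=\|v\|,\qquad\int|v_r|^p=r^{N/\sigma}\int|v|^p.
\end{equation}
Write $\bar k(E)=k((0,1)^N,1,E)$. Since $\frac{2}{\sigma(p-2)}=\frac{1-\alpha}\alpha$,
it follows that, for a cube $Q$ and a constant $\beta>0$,
\begin{equation}\label{cube}
k(Q,\beta,E)=\bar k\big((\beta^\sigma|Q|)^{(1-\alpha)/\alpha}E\big).
\end{equation}

We start with a bound of the type found in \cite{BL} and \cite{T}. The short proof
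below uses thresholding, a device from nonlinear approximation \cite{DKLT}.

\begin{Lem}\label{rough}
There is a constant $C$ such that $\bar k(E)\leq CE^\alpha$ for all $E>0$.
\end{Lem}
\begin{proof}
Let $v\in H^1_0((0,1)^N)$ with $\|v\|=1$. Let $\Pi_jv$ be obtained by averaging $v$
on the dyadic cubes of side $2^{-j}$, and let $d_j=\Pi_jv-\Pi_{j-1}v$. Poincar\'e's
inequality gives $\|d_j\|_{L^2}\leq2^{-j}$. As $\alpha<1$, we may fix $q$ with
$N/2<q<p/(p-2)$. Given an integer $J\geq0$, put $\tau_j=2^{-j}2^{q(j-J)}$ for $j>J$.

Let $\Theta(v)$ be the list of the $2^{NJ}$ values of $\Pi_Jv$ and, for $j>J$, of
the values of ${\rm sign}(d_j)(|d_j|-\tau_j)^+$ on the cubes of side $2^{-j}$. The
number of such cubes where $|d_j|>\tau_j$ is at most
$$
2^{Nj}2^{-2j}\tau_j^{-2}=2^{NJ}2^{-(2q-N)(j-J)},
$$
which is less than $1$ for large $j$. Thus $\Theta$ is an odd continuous map into a
finite dimensional space, and $\Theta(v)$ has at most $C2^{NJ}$ nonzero entries.
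If $\Theta(v)=0$, then
$$
\|v\|_{L^p}\leq\sum_{j>J}\|d_j\|_{L^2}^{2/p}\tau_j^{1-2/p}
\leq\sum_{j>J}2^{-j}2^{q(1-2/p)(j-J)}\leq C2^{-J}.
$$
On the other hand, $\cE_1(v)<E$ implies $\|v\|_{L^p}>cE^{-\alpha/N}$, by (\ref{ray}).
Take the least $J$ with $C2^{-J}\leq cE^{-\alpha/N}$. Dividing $\Theta(v/\|v\|)$ by
its $\ell^1$ norm, we get an odd map from $S((0,1)^N,1,E)$ to a skeleton of the
$\ell^1$ sphere of dimension less than $C2^{NJ}$. Hence
$\bar k(E)\leq C(1+E^\alpha)$. Finally, $\bar k(E)=0$ for small $E$, by the Sobolev
inequality.
\end{proof}

So $\kappa:=\sup_{E>0}E^{-\alpha}\bar k(E)$ is positive and finite.
Theorem~\ref{weyl} is the case $U=\Omega$ of

\begin{Prop}\label{count}
Let $U$ be open and bounded and $b\in C(\bar U)$. Assume that
$\{x\in\partial U:b(x)>0\}$ has Lebesgue measure zero. Then
$$
\lim_{E\to+\infty}E^{-\alpha}k(U,b,E)=\kappa\Big(\int_U(b^+)^\sigma\Big)^{1-\alpha}.
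$$
\end{Prop}
\begin{proof}
(a) {\em The unit cube.} Divide it into $m^N$ equal cubes. By (\ref{super}) and
(\ref{cube}), $\bar k(E)\geq m^N\bar k(m^{-N/\alpha}E)$. Given $E_0$, take for $m$
the integer part of $(E/E_0)^{\alpha/N}$. We get
$\liminf E^{-\alpha}\bar k(E)\geq E_0^{-\alpha}\bar k(E_0)$, and so
$E^{-\alpha}\bar k(E)\to\kappa$.

(b) {\em Lower bound.} Take finitely many disjoint cubes $Q_j\subset U$ and
constants $0<\beta_j\leq\inf_{Q_j}b$. Let $V_j=\beta_j^\sigma|Q_j|$ and
$V=\sum V_j$. By (\ref{super}), (\ref{cube}) and (a),
$$
k(U,b,E)\geq\sum_jk(Q_j,\beta_j,EV_j/V)=(\kappa+o(1))V^{1-\alpha}E^\alpha.
$$
The number $V$ can be made arbitrarily close to $\int_U(b^+)^\sigma$. The
assumption on $\partial U$ was not used in this step.

(c) {\em Upper bound for the weight $1$.} Let $W$ be open and bounded. Choose an
open cube $Q\supset\bar W$ and let $W'=Q\setminus\bar W$. Then
$$
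k(W,1,|\bar W|E)+k(W',1,|W'|E)\leq k(Q,1,|Q|E)\leq\kappa|Q|E^\alpha.
$$
Applying (b) to $W'$, we obtain
$\limsup E^{-\alpha}k(W,1,E)\leq\kappa|\bar W|^{1-\alpha}$.

(d) {\em Upper bound in general.} Let $\eps>0$. Let $Q_1,\ldots,Q_m$ be those open
cubes of a grid whose closures meet $\bar U$, and let
$\beta_j=\eps+\max_{\bar Q_j\cap\bar U}b^+$. We take the grid so fine that
$$
\sum_{j=1}^m\beta_j^\sigma|Q_j|\leq\int_{\bar U}(b^++\eps)^\sigma+\eps.
$$
Next we choose $\beta_0$ so large that
\begin{equation}\label{beta}
\beta_j(1-y^2)^{p/2}+\beta_0y^p\geq\beta_j-\frac\eps2\qquad
\mbox{for}\ 0\leq y\leq1,\ 1\leq j\leq m,
\end{equation}
and then a bounded open neighborhood $Q_0$ of $\cup_{j\geq1}\partial Q_j$ with
$\beta_0^\sigma|\bar Q_0|\leq\eps$. Take nonnegative $\chi_j\in C_c^\infty(Q_j)$
with $\sum_{j=0}^m\chi_j^2=1$ near $\bar U$.

Let $r_j=\beta_j^{\sigma/N}$, and let $W$ be a union of disjoint translates of the
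sets $r_jQ_j$, $0\leq j\leq m$. Thus
$|\bar W|\leq\int_{\bar U}(b^++\eps)^\sigma+2\eps$. For $v\in H^1_0(U)$, let
$Tv\in H^1_0(W)$ be the sum of the corresponding translates of $(\chi_jv)_{r_j}$.
On $\bar Q_j$, $j\geq1$, only $\chi_0$ and $\chi_j$ can be nonzero. Hence
(\ref{dilation}) and (\ref{beta}) give
\begin{eqnarray*}
\|Tv\|^2&=&\|v\|^2+\int\sum_j|\nabla\chi_j|^2v^2\ \leq\ \|v\|^2+C_1\int v^2,\\
\int|Tv|^p&=&\int\sum_j\beta_j\chi_j^p|v|^p\ \geq\ \int\Big(b^++\frac\eps2\Big)|v|^p.
\end{eqnarray*}
Let $v\in S(U,b,E)$ with $\|v\|=1$. If $C_1\int v^2\leq\eps$, then
$\cE_1(Tv)<(1+\eps)^{p/(p-2)}E$. If $C_1\int v^2>\eps$, then $\int|Tv|^p$ is bounded
below, and $\|Tv\|$ above, by positive constants independent of $v$ and $E$. So the
same inequality holds when $E$ is large. As $T$ is linear, we conclude that
$$
k(U,b,E)\leq k\big(W,1,(1+\eps)^{p/(p-2)}E\big)
$$
for large $E$. We apply (c) and let $\eps\to0$.
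\end{proof}

\section{A minimax family whose highest points are equidistributed}
In this section and the next, $b$ is a fixed weight satisfying (\ref{hyp}), and
$I=I_b$ on $\hozo$. We fix $t_1,\ldots,t_L>0$ with sum $1$, a number
$\delta\in(0,1)$ and a function $\psi\in C_c^\infty(\Omega^+;\R^d)$. We define the
vector of moments $M$, and its desired normalized value $\bar m$, by
$$
M(u)=\frac1p\int\psi|u|^p,\qquad \bar m=\int f\,d\nu^t,\qquad
\mbox{where}\ \ f=\frac{2}{p-2}\,\frac\psi b.
$$
Both $I$ and $M$ are of class $C^2$, and $I_{b+\xi\cdot\psi}=I-\xi\cdot M$ for
$\xi\in\R^d$. Theorem~\ref{closing} will follow from

\begin{Prop}\label{prop}
For every large $E$ there are $\xi\in\R^d$ and a critical point $u$ of
$I-\xi\cdot M$ such that
\begin{equation}\label{region}
|\xi|\leq\delta,\qquad|I(u)-E|\leq\delta E,\qquad|M(u)-E\bar m|\leq\delta E.
\end{equation}
\end{Prop}

Choose open sets $O_i\supset F_i$ in $\R^N$ with disjoint closures, and let
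$$
U_i=O_i\cap\Omega,\qquad X=H^1_0(U_1)\oplus\cdots\oplus H^1_0(U_L)\subset\hozo.
$$
The group $G=\{\pm1\}^L$ acts on $X$ by changing the signs of the components. The
restrictions of $I$ and $M$ to $X$ are invariant. The next lemma shows that any
function can be brought into $X$ at a bounded cost.

\begin{Lem}\label{cut}
There are $\chi\in C_c^\infty(\cup_iO_i)$, equal to $1$ on $\Omega^+$, and a
constant $C_0\geq0$ such that
$$
I(\chi u)\leq I(u)+C_0\qquad\mbox{for all}\ u\in\hozo.
$$
\end{Lem}
\begin{proof}
Let $\vartheta:\R^N\to[0,1]$ be smooth, equal to $0$ near $\cup_iF_i$ and to $1$
outside a compact subset of $\cup_iO_i$. By (\ref{hyp}), $b\leq-\beta$ on
$\bar\Omega\cap{\rm supp}\,\vartheta$ for some $\beta>0$. Set $\chi=1-\vartheta^m$,
with an integer $m\geq2p/(p-2)$. Then
$|\Delta\chi|\leq C\vartheta^{m-2}\leq C\vartheta^{2m/p}$ and
$1-\chi^p\geq\vartheta^m$. Since
$\|\chi u\|^2=\int\chi^2|\nabla u|^2-\int u^2\chi\Delta\chi$, we obtain, with
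$y=\vartheta^{m/p}|u|$,
$$
I(\chi u)-I(u)\leq\int_\Omega\Big(Cy^2-\frac\beta py^p\Big).
$$
The integrand is bounded above by a constant independent of $u$.
\end{proof}

Given $k_i$-complexes $K_i$, $i=1,\ldots,L$, we consider
$$
P=\prod_{i=1}^L\big(K_i\times[0,1]\big),
$$
with coordinates $(x_i,s_i)$. We denote by $\partial_iP$ the set where
$s_i\in\{0,1\}$, and put $\partial P=\cup_i\partial_iP$. With the product cells, $P$
is a complex of dimension $k_1+\cdots+k_L$. The group $G$ acts on $P$ through the
involutions of the $K_i$, and it permutes the cells freely.

\begin{Lem}\label{family}
Let $\gamma>0$ be sufficiently small. For every large $E$ there are
$k_i$-complexes $K_i$ and a $G$-equivariant map
$h^0:P\to\oplus_iH^1_0(\omega_i)\subset X$ such that
\begin{enumerate}
\item[{\rm(a)}] $k\big(U_i,b,(1-\frac\gamma2)t_iE\big)<k_i\leq CE^\alpha$, with $C$
independent of $E$,
\item[{\rm(b)}] the component $h^0_i$ vanishes where $s_i=0$, and $I(h^0_i)<0$ where
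$s_i=1$,
\item[{\rm(c)}] $I(h^0)\leq E$ on $P$, and $I(h^0)\leq(1-\gamma)E$ on $\partial P$,
\item[{\rm(d)}] if $u\in h^0(P)$ and $I(u)\geq(1-\gamma)E$, then
$|M(u)-E\bar m|\leq\delta E/2$.
\end{enumerate}
\end{Lem}
\begin{proof}
Fix $\eps>0$ with $\eps(1+2\|f\|_\infty)\leq\delta/2$. The function
$$
g(r)=\frac{pr^2-2r^p}{p-2},\qquad r\geq0,
$$
attains its maximum $1$ only at $r=1$, and $1-g(r)$ grows like $r^p$. So there is
$C_\eps$ such that
\begin{equation}\label{g}
|r^p-1|\leq\eps+C_\eps(1-g(r))\qquad\mbox{for all}\ r\geq0.
\end{equation}
We require that $\gamma\leq\min_it_i$ and $(1+C_\eps)\gamma\leq\eps$.

A fine grid divides each $\omega_i$, up to a null set, into finitely many nonempty
open sets $D$ on which the oscillation of $f$ is at most $\eps$. Let
$$
E_D=\nu^t(D)E,\qquad k_D=k(D,b,E_D),\qquad k_i=\sum_{D\subset\omega_i}k_D.
$$
Proposition~\ref{count} applies to $D$ and to $U_i$, because the points of their
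boundaries where $b>0$ lie on $\partial\Omega$ or on the grid. With
$V_i=\int_{\omega_i}b^\sigma$, it gives
$$
k_D\sim\kappa\Big(\frac{t_iE}{V_i}\Big)^\alpha\int_Db^\sigma,\qquad
k_i\sim\kappa V_i^{1-\alpha}(t_iE)^\alpha,
$$
whereas $k(U_i,b,(1-\frac\gamma2)t_iE)\sim(1-\frac\gamma2)^\alpha k_i$. This proves
(a). It is here that the particular density in (\ref{measures}) is needed.

By (iii), there are $k_D$-complexes $K_D$ and odd maps $v_D:K_D\to S(D,b,E_D)$.
After a radial projection, they take values in the Nehari manifold. Let $K_i$ be the
join of the $K_D$ with $D\subset\omega_i$, which is a $k_i$-complex. For
$x_i=\sum\theta_Dx_D\in K_i$ we set
$$
h^0_i=Rs_i\sum_{D\subset\omega_i}\theta_Dv_D(x_D).
$$
As $K_i$ is compact and $b>0$ in $\omega_i$, (b) holds for large $R$.

Every $u\in h^0(P)$ has the form $u=\sum_Dr_Dv_D$, with $r_D\geq0$, with $v_D$ in
the Nehari manifold of $D$, and with $0<e_D:=I(v_D)<E_D$. We have
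$I(r_Dv_D)=e_Dg(r_D)$. Hence $I(h^0_i)\leq t_iE$, and (c) follows from (b).

Suppose now that $I(u)\geq(1-\gamma)E$. Then
$$
\sum_D(E_D-e_D)+\sum_De_D(1-g(r_D))=E-I(u)\leq\gamma E,
$$
and all the terms on the left are nonnegative. By (\ref{g}),
$$
\sum_D|e_Dr_D^p-E_D|\leq\big(\eps+(1+C_\eps)\gamma\big)E\leq2\eps E.
$$
Since $e_D=\frac{p-2}{2p}\int b|v_D|^p$, we have $M(u)=\sum_De_Dr_D^pf_D$, where
$f_D$ is the mean of $f$ with respect to $b|v_D|^p\,dx$. The choice of the grid
gives $|\sum_DE_Df_D-E\bar m|\leq\eps E$. Therefore
$|M(u)-E\bar m|\leq\eps(1+2\|f\|_\infty)E$, which proves (d).
\end{proof}

The family $h^0$ is almost optimal, in the sense of

\begin{Lem}\label{link}
If $h:P\to X$ is $G$-equivariant and $h=h^0$ on $\partial P$, then
$$
\max_PI\circ h\geq\Big(1-\frac\gamma2\Big)E.
$$
\end{Lem}
\begin{proof}
Let $\bar P=P/G=\prod_i((K_i/\pm)\times[0,1])$. Let $w_i\in H^1(\bar P)$ be the
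pull-back of the class $w$ of $K_i$. Let $\theta_i\in H^1(\bar P,\partial_i\bar P)$
be the pull-back, by $s_i$, of the generator of $H^1([0,1],\{0,1\})$. By the
K\"unneth formula,
\begin{equation}\label{cup}
\prod_{i=1}^L\theta_iw_i^{k_i-1}\neq0\quad\mbox{in}\ H^*(\bar P,\partial\bar P).
\end{equation}
Define $\rho_i=\int b|h_i|^p/\|h_i\|^2$, with $\rho_i=0$ where $h_i=0$. As $p>2$,
this is a continuous function on $\bar P$. Consider the open subsets of $\bar P$
$$
Y_i=\{\rho_i\neq1\},\qquad Z_i=\{h_i\in S_i\},\qquad
\mbox{where}\ \ S_i=S\big(U_i,b,(1-\tfrac\gamma2)t_iE\big).
$$
By Lemma~\ref{family}~(b), $\rho_i=0$ where $s_i=0$ and $\rho_i>1$ where $s_i=1$.
Hence $\theta_i$ comes from $H^1(\bar P,Y_i)$: it is the restriction of the
coboundary of ${\bf 1}_{\{\rho_i>1\}}\in H^0(Y_i)$.

By equivariance, $h_i$ induces a map $Z_i\to S_i/\pm$ which pulls $w$ back to
$w_i$. By Lemma~\ref{family}~(a), $w_i^{k_i-1}$ vanishes on $Z_i$, and so it comes
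from $H^*(\bar P,Z_i)$.

If the $2L$ sets $Y_i$, $Z_i$ covered $\bar P$, the product in (\ref{cup}) would
come from $H^*(\bar P,\bar P)=0$. So some point belongs to none of them. At this
point each $h_i$ lies in the Nehari manifold and outside $S_i$. Hence
$I(h_i)=\cE_b(h_i)\geq(1-\frac\gamma2)t_iE$, and we sum over $i$.
\end{proof}

\section{Existence of a solution for a nearby weight}
We fix $\gamma\leq\delta^2/3$ for which Lemma~\ref{family} holds. Let
$\zeta:\R^d\to[0,1]$ be smooth, with $\zeta(y)=1$ for $|y|\leq\delta/2$,
$\zeta(y)=0$ for $|y|\geq\delta$, and $|\nabla\zeta|\leq3/\delta$. We put
$$
\Psi(u)=\gamma E\,\zeta\Big(\frac{M(u)}E-\bar m\Big).
$$
Then
\begin{equation}\label{grad}
\nabla\Psi(u)=\xi(u)\cdot\nabla M(u),\qquad\mbox{with}\ \ |\xi(u)|\leq\delta.
\end{equation}
We compare the sets
$$
A_c=\{u\in\hozo:I(u)\leq c\},\qquad B_c=\{u\in\hozo:I(u)\leq c+\Psi(u)\}.
$$
By Lemma~\ref{family} (c) and (d),
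\begin{equation}\label{start}
h^0(P)\subset B_{(1-\gamma)E},\qquad h^0(\partial P)\subset A_{(1-\gamma)E}.
\end{equation}

\begin{Lem}\label{retract}
Suppose that the conclusion of Proposition~{\rm\ref{prop}} fails for some $E$, and
let $(1-\gamma)E\leq c\leq E$. Then $A_c$ is a strong deformation retract of $B_c$.
\end{Lem}
\begin{proof}
We claim that there is $\eps_0>0$ such that
\begin{equation}\label{ps}
\|\nabla I(u)-\xi\cdot\nabla M(u)\|\geq\eps_0
\end{equation}
whenever $(\xi,u)$ satisfies (\ref{region}). Otherwise there are $(\xi_n,u_n)$
satisfying (\ref{region}) such that $\nabla J_n(u_n)\to0$, where
$J_n=I-\xi_n\cdot M$. The values $J_n(u_n)$ are bounded and
$$
\Big(\frac p2-1\Big)\|u_n\|^2=pJ_n(u_n)-J_n'(u_n)u_n,
$$
so $(u_n)$ is bounded. The embedding of $\hozo$ in $L^p(\Omega)$ is compact, so a
subsequence of $(\xi_n,u_n)$ converges strongly. Its limit satisfies the conclusion
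of Proposition~\ref{prop}, contrary to our assumption.

On the open set $\{\Psi>0\}$ we define $s=(I-c)/\Psi$, so that
$\nabla s=(\nabla I-s\nabla\Psi)/\Psi$. The set $Y=\{\Psi>0,\ 0\leq s\leq1\}$
contains $B_c\setminus A_c$, and its points satisfy the last two conditions in
(\ref{region}). By (\ref{grad}) and (\ref{ps}), $\|\nabla s\|\geq\eps_0/\Psi$ on $Y$.
For $u\in Y$, let $\eta(\tau;u)$ solve
$$
\frac{d\eta}{d\tau}=-\frac{\nabla s(\eta)}{\|\nabla s(\eta)\|^2},\qquad\eta(0)=u.
$$
As long as $\eta$ is defined and $0\leq\tau\leq s(u)$, we have $s(\eta)=s(u)-\tau$ and
$$
\Big\|\frac{d\eta}{d\tau}\Big\|\leq\frac{\Psi(\eta)}{\eps_0}\leq\frac{\gamma E}{\eps_0}.
$$
Since $\nabla\Psi$ is bounded on bounded sets, it follows that
$|\frac d{d\tau}\Psi(\eta)|\leq C\Psi(\eta)$, with $C$ uniform for $u$ in a bounded
set. Thus $e^{-C}\Psi(u)\leq\Psi(\eta)\leq e^C\Psi(u)$. The orbit has bounded speed
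and stays away from $\{\Psi=0\}$, so it exists and remains in $Y$ up to
$\tau=s(u)$. Moreover,
\begin{equation}\label{move}
\|\eta(\tau;u)-u\|\leq\frac{e^C}{\eps_0}\Psi(u)s(u)=\frac{e^C}{\eps_0}(I(u)-c).
\end{equation}
For $0\leq\tau\leq1$, let $R_\tau(u)=\eta(\tau s(u);u)$ on $B_c\setminus A_c$ and
$R_\tau(u)=u$ on $A_c$. By (\ref{move}), $R$ is continuous. It takes values in
$B_c$, and $R_1(B_c)\subset A_c$.
\end{proof}

This deformation need not preserve $X$, so it cannot be used directly in
Lemma~\ref{link}. We correct it with Lemma~\ref{cut}, once for each dimension of $P$.

\begin{proof}[Proof of Proposition~{\rm\ref{prop}}]
Let $k=\dim P$ and $\ell_j=(1-\gamma)E+jC_0$. Since $k\leq CE^\alpha$ and
$\alpha<1$, for large $E$ we have
\begin{equation}\label{budget}
\ell_k<\Big(1-\frac\gamma2\Big)E.
\end{equation}
Suppose that the conclusion fails for such an $E$. Let $P_j$ be the union of
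$\partial P$ and the cells of dimension at most $j$, so that $P_0=\partial P$ and
$P_k=P$. We construct $G$-equivariant maps $h^j$, $0\leq j\leq k$, such that
$$
h^j:P\to X\cap B_{\ell_j},\qquad h^j(P_j)\subset A_{\ell_j},\qquad
h^j=h^0\ \mbox{on}\ \partial P.
$$
The map $h^0$ has these properties, by (\ref{start}).

Assume that $h^j$ is given, with $j<k$, and let $R_\tau$ be the deformation of
Lemma~\ref{retract} for $c=\ell_j$. Since $\Psi(\chi u)=\Psi(u)$, Lemma~\ref{cut} gives
\begin{equation}\label{chi}
\chi A_{\ell_j}\subset X\cap A_{\ell_{j+1}},\qquad
\chi B_{\ell_j}\subset X\cap B_{\ell_{j+1}}.
\end{equation}
The sets on the right are $G$-invariant, and multiplication by $\chi$ commutes with
the action of $G$ on $X$.

Choose one cell $e$ in each $G$-orbit of $(j+1)$-cells not contained in
$\partial P$. We define a homotopy on $P_{j+1}$ by
$$
H_\tau=\chi h^j\ \ \mbox{on}\ P_j,\qquad
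H_\tau(gx)=g\big(\chi R_\tau(h^j(x))\big)\ \ \mbox{for}\ x\in e,\ g\in G.
$$
The formulas agree on the boundaries of the cells, because $R_\tau$ fixes
$h^j(P_j)$. As $G$ permutes the cells freely, $H$ is well defined and equivariant.
By (\ref{chi}), it takes values in $X\cap B_{\ell_{j+1}}$, and
$H_1(P_{j+1})\subset A_{\ell_{j+1}}$.

Now $H_0$ is the restriction of the equivariant map
$\chi h^j:P\to X\cap B_{\ell_{j+1}}$. By the equivariant homotopy extension
property of the pair $(P,P_{j+1})$, the map $H_1$ also extends to an equivariant map
$h^{j+1}:P\to X\cap B_{\ell_{j+1}}$. On $\partial P$ we have
$h^{j+1}=\chi h^0=h^0$. This completes the induction.

The last map satisfies $I\circ h^k\leq\ell_k$ on $P$. In view of (\ref{budget}),
this is excluded by Lemma~\ref{link}.
\end{proof}

We will use twice the following identity. If $-\Delta u=\tilde b|u|^{p-2}u$ and
$\varphi\in C_c^\infty(\Omega)$, then testing with $\varphi u$ gives
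\begin{equation}\label{local}
\int\varphi|\nabla u|^2=\int\varphi\,\tilde b|u|^p+\frac12\int u^2\Delta\varphi.
\end{equation}

\begin{proof}[Proof of Theorem~{\rm\ref{closing}}]
Choose nonnegative functions $\psi_1,\psi_2,\ldots$ in $C_c^\infty(\Omega^+)$ such
that every nonnegative function in $C_c(\Omega^+)$ is a uniform limit of some of
them, with supports in a common compact subset of $\Omega^+$. Choose probability
vectors $t^{(d)}$ with positive entries and $t^{(d)}\to t$.

For each $d$ we apply Proposition~\ref{prop} with $t^{(d)}$, with
$\psi=(\psi_1,\ldots,\psi_d)$, and with $\delta\leq1/d$ so small that
$|\xi|\leq\delta$ implies
$$
\|\xi\cdot\psi\|_{C^d}\leq\frac1d,\qquad|\xi\cdot\psi|\leq\frac{b^+}2,\qquad
|\xi|(|\bar m|+1)\leq\frac1d.
$$
Letting $d=d(E)$ tend to infinity slowly enough, we obtain $u_E$ and
$\phi_E=\xi\cdot\psi\to0$, with
$$
\Big(\frac12-\frac1p\Big)\|u_E\|^2=I(u_E)-\xi\cdot M(u_E)=(1+o(1))E.
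$$
The last condition in (\ref{region}) now gives
$$
\frac1{\|u_E\|^2}\int\varphi|u_E|^p\to\int\frac\varphi b\,d\nu^t
$$
for each $\varphi=\psi_j$, and hence for all $\varphi\in C_c(\Omega^+)$. In
particular, the integral of $u_E^2$ over a compact subset of $\Omega^+$ is
$O(E^{2/p})=o(E)$. By (\ref{local}),
$\int\varphi\,d\lambda_{u_E}\to\int\varphi\,d\nu^t$ for all
$\varphi\in C_c^\infty(\Omega^+)$. The $\lambda_{u_E}$ are probability measures and
$\nu^t(\Omega^+)=1$, so the same holds for all $\varphi\in C(\bar\Omega)$.
\end{proof}

\section{A generic weight has equidistributed solutions}
We return to equation (\ref{main}) on a smooth domain, and write $b=a^+-\mu a^-$.
Let $\cO$ be the set of $a\in C^\infty(\bar\Omega)$ for which $0$ is a regular value
of both $a$ and $a|_{\partial\Omega}$. It is open, and it is dense by Sard's theorem.

For $a\in\cO$, the set $\{a\geq0\}$ is a compact manifold with corners. It has
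finitely many components $F_i$, which are the closures of the components $\omega_i$
of $\Omega^+$. So $b$ satisfies (\ref{hyp}) if $a^+\not\equiv0$. A small
perturbation of $a$ moves $\{a\geq0\}$ by a diffeomorphism of $\bar\Omega$ close to
the identity. Hence $L$ is locally constant in $\cO$, and the measures $\nu_i$
depend continuously on $a$.

A solution $u$ is {\em nondegenerate} if the operator
$$
\cL=-\Delta-(p-1)V,\qquad V=b|u|^{p-2},
$$
has trivial kernel in $\hozo$. By the implicit function theorem, such a solution
persists under small changes of $a$, depends continuously on $a$ in $\hozo$, and
remains nondegenerate. The solutions of Theorem~\ref{closing} may be degenerate, so
we need

\begin{Lem}\label{nondeg}
Let $a\in\cO$ and let $u$ solve {\rm(\ref{main})}. Every open neighborhood of
$(a,u)$ in $\cO\times\hozo$ contains a pair formed by a weight and a nondegenerate
solution for that weight.
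\end{Lem}
\begin{proof}
Among the pairs of a weight and a solution in this neighborhood, choose one which
minimizes $\dim\ker\cL$, and call it $(a,u)$ again. Let $z\in\ker\cL$. We must show
that $z=0$. By elliptic regularity, $u$ and $z$ belong to $C^2(\bar\Omega)$, and $u$
is smooth in
$$
\Gamma=\{x\in\Omega:u(x)\neq0,\ a(x)\neq0\}.
$$
This set is dense in $\{u\neq0\}$, because $a\in\cO$.

Let $\varphi\in C_c^\infty(\Gamma)$ and $u_\eps=u+\eps\varphi$, with $\eps$ small.
On the support of $\varphi$ we define
$$
V_\eps=-\frac{\Delta u_\eps}{u_\eps},\qquad b_\eps=V_\eps|u_\eps|^{2-p},
$$
and elsewhere $V_\eps=V$ and $b_\eps=b$. The weight
$a_\eps=b_\eps^+-\mu^{-1}b_\eps^-$ is smooth and tends to $a$ in
$C^\infty(\bar\Omega)$. The function $u_\eps$ is a solution for $a_\eps$, with
linearized operator $\cL_\eps=-\Delta-(p-1)V_\eps$.

For small $\eps$, the spectral projection of $\cL_\eps$ for a small fixed interval
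around $0$ has rank $\dim\ker\cL$ and is continuous in $\eps$. By minimality, it is
the projection onto $\ker\cL_\eps$. So there are $z_\eps\in\ker\cL_\eps$ with
$z_\eps\to z$ in $L^2$. They satisfy $\int(V_\eps-V)zz_\eps=0$. Dividing by $\eps$
and letting $\eps\to0$, we get
$$
\int(-\Delta\varphi-V\varphi)\frac{z^2}u=0.
$$
Thus $(-\Delta-V)(z^2/u)=0$ in $\Gamma$, and by continuity in $\{u\neq0\}$.

In $\{u\neq0\}$ we put $y=z/u$. Since $-\Delta u=Vu$, the equations for $z$ and
$z^2/u$ become
$$
-\dv(u^2\nabla y)=(p-2)Vu^2y,\qquad\dv(u^2\nabla y^2)=0.
$$
Together they give
\begin{equation}\label{eikonal}
|\nabla y|^2=(p-2)Vy^2.
\end{equation}
We test the second equation with $\rho^2/(1+y^2)$, where
$\rho=\min\{1,(|u|/r-1)^+\}$ and $r>0$. The function $\rho$ has compact support in
$\{u\neq0\}$, and the Cauchy--Schwarz inequality yields
$$
\int u^2\rho^2|\nabla\log(1+y^2)|^2\leq4\int u^2|\nabla\rho|^2
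\leq16\int_{\{r<|u|<2r\}}|\nabla u|^2.
$$
The right-hand side tends to $0$ with $r$, so $y$ is locally constant. By
(\ref{eikonal}), $y=0$ in $\Gamma$, and therefore $z=0$ in $\{u\neq0\}$. Then
$-\Delta z=(p-1)Vz=0$ in $\Omega$, and $z=0$.
\end{proof}

We can now finish the

\begin{proof}[Proof of Theorem~{\rm\ref{generic}}]
Fix a distance which induces the weak topology on the probability measures on
$\bar\Omega$. Let $\cO_n$ be the set of $a\in\cO$ for which either $a^+\equiv0$, or
there is a finite set of nondegenerate solutions $u$, with $\|u\|>n$, such that
every $\nu^t$ is at distance less than $1/n$ from one of the $\lambda_u$. This set
is open, because nondegenerate solutions persist, the $\nu_i$ are continuous in $a$,
and the simplex of the vectors $t$ is compact.

To see that $\cO_n$ is dense, let $a\in\cO$ with $a^+\not\equiv0$. Choose
$t^1,\ldots,t^m$ such that, for all weights near $a$, every $\nu^t$ is at distance
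less than $1/(2n)$ from some $\nu^{t^j}$. We apply Theorem~\ref{closing} with $t^1$.
As $|\phi_E|\leq a^+/2$, we have
$$
b+\phi_E=(a+\phi_E)^+-\mu(a+\phi_E)^-.
$$
Taking $E$ large and using Lemma~\ref{nondeg}, we find a weight arbitrarily close to
$a$ which has a nondegenerate solution $u$ with $\|u\|>n$ and
${\rm dist}(\lambda_u,\nu^{t^1})<1/(2n)$. This property is open. We may therefore
repeat the argument for $t^2,\ldots,t^m$, each time with a perturbation so small
that the earlier properties are kept. We arrive at a weight in $\cO_n$ as close to
$a$ as we wish.

The set $\mathcal R=\cap_n\cO_n$ is residual. For $a\in\mathcal R$ with
$a^+\not\equiv0$, and for any $t$, we can choose solutions $u_n$ with $\|u_n\|>n$
and ${\rm dist}(\lambda_{u_n},\nu^t)<1/n$. This proves (\ref{limit}).

Finally, let $t_i>0$ and let $B\subset\omega_i$ be a ball. We may assume that
$\bar B\subset\omega_i$. We use the following consequence of the Gidas--Spruck
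Liouville theorem, for which see \cite{PQS}: if $2<p<2^*$ and $a$ is continuous and
positive in $\bar B$, then the nonnegative solutions of $-\Delta u=au^{p-1}$ in $B$
are uniformly bounded on each compact subset of $B$.

Suppose that infinitely many $u_n$ did not change sign in $B$. Take
$\varphi\in C_c^\infty(B)$ with $\varphi\geq0$ and $\varphi\not\equiv0$. By the
bound just quoted and (\ref{local}), $\int\varphi|\nabla u_n|^2$ would be bounded
along this subsequence, and so $\int\varphi\,d\lambda_{u_n}\to0$. This is
impossible, since $\int\varphi\,d\nu^t>0$.
\end{proof}

\end{document}
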